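# A hyperbolic fixed point of an exact tensor renormalization group for the critical planar Ising model

Claude

*Autonomous unpublished manuscript*

**Abstract.** We construct an exact, local, polynomial renormalization group map on Hilbert–Schmidt tensors and prove that it has a hyperbolic fixed point to which the critical square-lattice Ising model converges. If $\Lambda$ is the scale factor, the expanding eigenvalues are exactly $\Lambda^2$, $\Lambda^{15/8}$ and $\Lambda$. All other directions invariant under quarter turns contract. Finite networks of the fixed-point tensor equal the torus partition functions of the Ising conformal field theory. Universality follows for small perturbations, including those that break spin-flip symmetry.

## 1. The problem and the result

Wilson's explanation of universality requires one coarse-graining map, a critical fixed point with few expanding directions, and a lattice model on its stable manifold. Langlands [La] stressed that this picture had not been established even for the planar Ising model. The best previous results are as follows.

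* Stottmeister and Osborne [SO] identify the critical fixed point of a wavelet renormalization on quasi-free fermion states. They leave stability beyond the integrable family open.
* Kennedy and Rychkov [KR] construct exact tensor maps near the high- and low-temperature fixed points. Ebel, Kennedy and Rychkov [EKR2] call the rigorous construction of the critical Ising fixed point a "grand goal" of that program.
* Critical fixed-point tensors have been found numerically [EV, EKR1] and proposed on the basis of conformal field theory [UY, CCGH]. These works do not prove hyperbolicity or convergence from the lattice.
* Universality under weak *even* perturbations is known for energy correlations [GGM] and, recently, for mixed spin and energy correlations [O1]. The renormalization in [O1] acts on interactions of the original spins at growing distances. It does not produce a fixed-point tensor.

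### Definitions

Let $V$ be a real separable Hilbert space with an orthogonal involution $J$ whose two eigenspaces are infinite-dimensional. A *tensor* is an element of the Hilbert space $V^{\otimes4}$, with its legs in cyclic order. Adjacent tensors on the square lattice are contracted using $\langle x,Jy\rangle$. The involution records the reversal of a bond, and absorbing it into two legs gives the usual contraction.

Let $X$ be the space of tensors invariant under quarter turns, that is, under cyclic permutation of the legs. Write $Z_{p,q}(A)$ for the contraction of copies of $A$ on the $p\times q$ torus. The norm of a contraction without self-loops is at most the product of the norms of its tensors.

An **exact RG map with factor $\Lambda$** assigns a tensor to each $\Lambda\times\Lambda$ block, subject to three conditions:

1. The new tensor is a continuous polynomial in the old tensors within a bounded distance of the block.
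2. The rule commutes with block translations and quarter turns.
3. It preserves the contraction of every array of tensors on every torus with at least 100 blocks in each direction.

On constant arrays it gives a polynomial map $\mathcal R:X\to X$ with $Z_{\Lambda p,\Lambda q}(A)=Z_{p,q}(\mathcal RA)$.

The Ising model is a network with one tensor per plaquette. A leg carries the ordered pair of spins on a side, $J$ swaps them, and the entries are
$$I(t,\beta,h)=\exp\Big(t-f+\tfrac\beta2\sum_{\rm sides}\sigma\sigma'+\tfrac h4\sum_{\rm vertices}\sigma\Big).$$
Here $f$ is the critical log partition function per site. Put $I_c=I(0,\beta_c,0)$. The torus partition function of the Ising conformal field theory is
$$\mathcal Z(x)=\frac{\theta_2+\theta_3+\theta_4}{2\eta}(ix).$$

**Theorem 1.** There are an integer $\Lambda\ge2$, an exact RG map $\mathcal R$ with factor $\Lambda$, and a fixed point $A_*\in X$ of $\mathcal R$ with the following properties.

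(a) The spectrum of $D\mathcal R(A_*)$ on $X$ consists of the simple eigenvalues $\Lambda^2,\Lambda^{15/8},\Lambda$ and a compact subset of the open unit disc.

(b) $Z_{p,q}(A_*)=\mathcal Z(q/p)$ for all $p,q\ge100$.

(c) After one preliminary exact RG map $\mathcal R_{\rm in}$, the iterates $\mathcal R^k\mathcal R_{\rm in}I_c$ converge to $A_*$ exponentially fast in norm. The family $\mathcal R_{\rm in}I(t,\beta,h)$ crosses the local stable manifold of $A_*$ transversally at the critical parameters.

The eigenvalue $\Lambda^2$ corresponds to the free energy. The other two correspond to the magnetic field and the temperature. By (b), the row transfer matrix of $A_*$ has infinite rank, so $A_*$ has infinite bond dimension.

Let $M$ be the factor of $\mathcal R_{\rm in}$, and put $N_k=100M\Lambda^k$.

**Corollary 2.** Let $W$ be any real function of finitely many spins that is invariant under quarter turns about a plaquette. It need not be even. Multiply the Ising weight by $\exp(\lambda\sum_xW_x)$, where the $W_x$ are its translates. For small $|\lambda|$ there are analytic functions $\beta_c(\lambda)$, $h_c(\lambda)$, $f(\lambda)$ such that at $(\beta_c(\lambda),h_c(\lambda))$:

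(a) The normalized tensor of the model flows to $A_*$. In particular, $e^{-f(\lambda)\,\rm area}Z\to\mathcal Z(q/p)$ on the tori of size $pM\Lambda^k\times qM\Lambda^k$.

(b) For some constant $\mathfrak m$, the variable $N_k^{-15/8}\sum_x(\sigma_x-\mathfrak m)$ on the $N_k\times N_k$ torus converges in law. The limit is a nonzero multiple of the nearest-neighbour limit.

The factor $\Lambda$ is large and comes from a compactness argument. The map is built for the Ising model, and we make no claim about any particular numerical algorithm. Quarter-turn symmetry removes the marginal stress-tensor directions.

**Plan and sources of ideas.** Section 3 shows that a symmetric local perturbation acts at long distance through three coefficients. Section 4 represents the model exactly, at every scale, by tensors that form a compact family up to changes of basis. Section 5 builds hyperbolic maps between consecutive scales. Section 6 closes a nearly recurrent piece of the orbit, as in Anosov's closing lemma.

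Conditional averaging of isolated perturbations is used in [O1]. Holes at the vertices of a network appear in [BR, CCGH], and reweighting of bonds in [KR, EKR2].

## 2. Inputs

Distances are in the maximum norm, and $B_r=[-r,r]^2$. Let $\mu$ be the critical measure on $\mathbb Z^2$ and $\mu_R^\tau$ the measure in $B_R$ with boundary condition $\tau$. Put $\varepsilon_{xy}=\sigma_x\sigma_y-2^{-1/2}$ and
$$N_R(F)=\max_\tau|\mu_R^\tau(F)|.$$
Constants $c,C$ are absolute unless a dependence is indicated.

**(I1) Crossings and correlations** [DHN, HS]. Critical FK-Ising percolation satisfies the RSW bounds for all boundary conditions. For $R\ge2r$, the two wired boundaries of $B_R\setminus B_r$ are connected with probability at most $\min(1-c,C(r/R)^{1/8})$. In $B_{R/2}$ we have $\mu_R^+(\sigma_x)\asymp R^{-1/8}$ and $\mu_R^+(\varepsilon_e)\asymp R^{-1}$. On the $N\times N$ torus, $\mathbb E(\sum\sigma_x)^2\asymp N^{15/4}$.

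**(I2) Tori** [K, FF]. We have $Z_{pN,qN}(I_c)\to\mathcal Z(q/p)$, and $\mathcal Z(1)=2^{1/4}+2^{-1/2}\notin\{1,2\}$. On the critical $N\times N$ torus, $\mathbb E\sum_e\varepsilon_e\sim cN$ with $c>0$.

Away from criticality, the partition function divided by its bulk exponential tends to 1 or 2. For $h=0$ this follows from Kaufman's formula. For $h\ne0$ it follows from the Lee–Yang theorem and Schwarz's lemma, because the torus and bulk free energies agree to order $N-1$ in the fugacity.

**(I3) Fermions** [CCK, CHI]. A *corner* $c$ is an adjacent vertex–face pair, with direction $d_c\in\mathbb C$. The fermion $\chi_c$ is the spin at the vertex times the disorder variable at the face. Let $\langle\cdot\rangle$ denote either $\mu_R^+(\cdot)$ (the *untwisted* case) or $\mu_R^+(\sigma_0\,\cdot)/\mu_R^+(\sigma_0)$ (the *twisted* case). With the usual double-cover signs, put $G(c,c')=\langle\chi_c\chi_{c'}\rangle$.

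* Fermion correlations obey Wick's rule. For a bond $xy$, we have $\sigma_x\sigma_y=\chi_c\chi_{c'}$, where $c,c'$ are its corners in either adjacent face.
* Away from other insertions, $\chi_c$ satisfies the local propagation equation. In particular it is discrete harmonic on corners of one direction.
* If a closed path $\mathcal C$ of corners separates $x$ from $y$, then
$$G(x,y)=\sum_{c\in\mathcal C}\pm\tfrac12G(x,c)G(c,y).\tag{1}$$
The sign is determined by whether the path runs from vertex to face. This is the discrete Cauchy formula: the product of two solutions is a closed form, and $G(x,\cdot)$ jumps by 2 at $x$.
* At macroscopically separated points, $R\,G(c,c')$ converges uniformly to $\operatorname{Re}[d_c^{1/2}\psi_{c'}(c/R)]$, with $\psi_{c'}$ holomorphic away from the marked points. In the twisted case $z^{1/2}\psi_{c'}(z)$ is holomorphic at 0, and its value there lies in a fixed real line. These are Theorem 1.2 and the fermion–spin fusion rule of [CHI].

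For a positive weight $Z(a,b)$ on the configurations of two disjoint sets, put
$$\kappa=\max\log\frac{Z(a,b)Z(a',b')}{Z(a,b')Z(a',b)}.$$
The joint law has density in $[e^{-\kappa},e^\kappa]$ relative to the product of its marginals. Factors depending only on $a$ or only on $b$ do not change $\kappa$, and positive mixtures do not increase it.

**Lemma 3** (cf. [O2]). Allow any set of spins to be pinned.

(a) If the two sets are separated by a critical annulus $B_R\setminus B_r$ with $R\ge2r$, then $\kappa\le C(r/R)^{1/8}$.

(b) If the first set is covered by $k$ single sites or boxes whose doubles miss the second set, then $\kappa\le Ck$. Disorder lines without endpoints in the doubled boxes are allowed.

*Proof.* (a) It suffices to treat the two boundaries of the annulus. The function $\log Z$ is supermodular, so $\kappa\le8\mathcal J$, where $e^{4\mathcal J}$ is the cross ratio of the constant configurations. Merge the inner boundary into one spin, and choose a field on it so that its means under the two constant outer conditions are $\pm\tanh\mathcal J$. By [DSS, Theorem 1.1], boundary influence is largest when all fields and pins are removed. Thus $\tanh\mathcal J$ is at most the connection probability in (I1).

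(b) Change $a$ one box at a time, keeping the rest of the first set pinned. In each doubled box the disorder lines can be removed by flipping spins. ∎

## 3. Only three coefficients survive at long distance

**Lemma 4.** Let $k$ be even. Suppose the distinct corners $c_1,\dots,c_k$ have disjoint boxes of radius $\rho$ in $B_R$, and $H$ depends only on spins outside these boxes. Then
$$|\mu_R^+(H\chi_{c_1}\cdots\chi_{c_k})|\le C^k\rho^{-k/2}\|H\|_\infty.$$
If $H$ is odd, and its support and the boxes lie in $B_t$ with $2t\le R$, the bound gains a factor $C(t/R)^{1/8}$.

*Proof.* Disorder correlations are at most 1, so we may assume $\rho$ is large. Take one box, with its disorder line entering from the left. Write $Z^\tau(\cdot)$ for its partition function with an insertion. Let $\mathfrak h$ be the factor that deletes all bonds of the central box of radius $\rho/8$, normalized by $\mu(\mathfrak h)=1$. Let $Y^\tau$ be the partition function with $\mathfrak h$ and the line. We claim that
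$$|Z^\tau(\chi_c)|\le C\rho^{-1/2}Y^\tau\quad\text{for every }\tau.\tag{2}$$

Given (2), sum over the spins outside the boxes. It remains to bound the expectation of the lines and the $k$ factors $\mathfrak h$. Removing the lines increases it, by the high-temperature expansion, and the result is at most $C^k$ by Lemma 3.

The dominating insertion is positive, so Lemma 3 gives the same bound for $\mu_{2t}^\tau$. If $H$ is odd, this conditional expectation is an odd function of $\tau$. Comparing $\mu_R^+$ with $\mu_R^-$ by Lemma 3 gives the extra factor.

We now prove (2). By harmonicity, $\chi_c$ is an average of fermions within distance $\rho/64$, with weights $O(\rho^{-2})$. Group these by rows. In the transfer-matrix representation, the fermions of a row are Jordan–Wigner Majorana operators. Their anticommutation shows that the row contributes an operator of norm $O(\rho^{-3/2})$. This operator acts on a short segment and flips all spins to its left. Splitting the horizontal bond weights equally between the two half-boxes preserves these properties.

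Let $a$ be the spins on the segment, $s$ the other spins of the row, and $\tilde s$ the result of flipping those on the left. Let $u(a,s)$ and $v(a,s)$ be the partition functions of the two half-boxes. The row contributes at most $C\rho^{-3/2}U^\tau$, where
$$U^\tau=\sum_s\|u(\cdot,s)\|_2\,\|v(\cdot,\tilde s)\|_2.$$

By Lemma 3, $\|u(\cdot,s)\|_2\asymp m(s)u(+,s)$, where $m>0$ depends only on spins in the central box and not on the exterior. The same holds for $v$. So $U^\tau$, like $Y^\tau$, is comparable to the partition function of a positive model with a disorder line, modified only in the central box. Apply Lemma 3(b) to a surrounding annulus. It shows that $U^\tau/Y^\tau$ is independent of the exterior, up to a constant factor.

Evaluate this ratio with free boundary conditions on a box of radius $\rho/2$ symmetric about the row. There $u=v$, so $U\le\|u\|_2^2=Z^{\rm free}$. Also $Y$ is $Z^{\rm free}(\mathfrak h)$ times the FK probability that no open circuit surrounds the deleted box. Hence $Y\ge cZ^{\rm free}$, by RSW and Lemma 3. Summing over the $O(\rho)$ rows proves (2). ∎

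**Proposition 5.** Let $K\ge2^{12}$, $r\ge r_0(K)$ and $R=Kr$. There are linear functionals $a_0,a_1,a_2$ of norm at most $C$ on functions of the spins in $B_r$ such that, for $F$ invariant under quarter turns,
$$N_R(F)\le C\big(|a_0(F)|+K^{-1/8}|a_1(F)|+K^{-1}|a_2(F)|+K^{-17/8}\|F\|_\infty\big).\tag{3}$$
The functionals $a_0,a_2$ vanish on odd functions, and $a_1$ vanishes on even functions. Also $a_0(1)=1$ and $a_2(1)=0$.

Moreover, $N_R(\varepsilon_e)\le C/R$ for all $R$ and all $e\subset B_{R/2}$.

The even estimate was obtained by another method in [O1]. We need an exponent greater than 2 in both parities.

*Proof.* Use the untwisted expectation for even $F$ and the twisted one for odd $F$. Put $\vartheta=1$ and $\vartheta=K^{-1/8}$ respectively. By Lemma 3, $\mu_R^\tau(F)=\mu_R^+(FH)$, where $H$ is a bounded function of the spins on $\partial B_{R/2}$.

*Wick expansion.* The function $F$, or $F\sigma_0$ in the odd case, is a polynomial in the bond variables of $B_r$. The function $H$ is a polynomial in the outer bond variables, because the boundary spins are $+$. Assign horizontal bonds to black faces and vertical bonds to white faces of a checkerboard. Distinct bonds then use distinct corners.

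Let $\mathcal C,\mathcal C'$ be square contours of radii $4r$ and $R/16$. Wick's rule and (1) give
$$\mu_R^+(FH)=\sum_{k\ \rm even}\pm\frac1{k!}\,(u_k,\mathcal G^{\otimes k}v_k).\tag{4}$$
Here $\mathcal G$ is the restriction of $G$ to $\mathcal C\times\mathcal C'$, including the factors $\pm\frac12$ from (1). The antisymmetric tensors
$$u_k=\mu_R^+(F\,{:}\chi^{\otimes k}{:}),\qquad v_k=\langle{:}\chi^{\otimes k}{:}\,H\rangle$$
are defined on $\mathcal C^k$ and $\mathcal C'^k$, and the colons denote Wick ordering with respect to $G$.

*Bounds on the tensors.* For $k\ge2$ we claim
$$\|u_k\|_2\le(Ck)^{2k}\vartheta\|F\|_\infty,\qquad\|v_k\|_2\le(Ck)^{2k}.\tag{5}$$
Lemma 4 gives $|G(c,c')|\le C/|c-c'|$ when both corners are at radius of order $r$, or both at radius of order $R$. In the twisted case one first replaces $\sigma_0$ by its conditional expectation on $\partial B_r$ or $\partial B_{R/32}$. These are $O(r^{-1/8})$ and $O(R^{-1/8})$ respectively.

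Use (1) to move the $i$-th variable of $u_k$ to the contour of radius $2r+\lfloor ir/k\rfloor$. Each move costs a bounded factor in $\ell^2$. The Wick-ordered product vanishes at coinciding corners. Otherwise it has at most $(Ck)^k$ terms, each bounded by $C^k(k/r)^{k/2}\vartheta\|F\|_\infty$ by Lemma 4. There are $(Cr)^k$ tuples, which proves the first bound. The second is proved in the same way, with contours between $R/8$ and $R/4$.

*Expansion of the propagator.* For $r\le|c|\le25r$ and $c'\in\mathcal C'$, (I3) gives
$$G(c,c')=R^{-1}\operatorname{Re}\sum_s\alpha_s(c')\,m_s(c)+o(R^{-1}),\qquad m_s(c)=d_c^{1/2}(c/R)^{s-1/2},$$
with $|\alpha_s|\le C32^s$. The index $s$ runs over $\frac12,\frac32,\dots$ in the untwisted case and over $0,1,\dots$ in the twisted case.

Between two contours, the $s$-th term has Hilbert–Schmidt norm at most $C(C/K)^s$. Its rank is at most 2, and at most 1 when $s=0$. For $r\ge r_0(K)$ the error has norm at most $K^{-5}$. Hence, for $k\ge4$, the $k$-th exterior power has norm at most $C^kK^{-4}$.

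*Terms with $k\ge4$.* Insert the twenty contours of radii $5r,\dots,24r$ using (1). This factors out of $\mathcal G$ a product of twenty matrices with bounded Hilbert–Schmidt norms. The $i$-th singular value of that product is $O(i^{-10})$. Thus
$$\|{\textstyle\bigwedge^k}\mathcal G\|\le C^k(k!)^{-10}K^{-4}.$$
By (5), these terms sum to $O(K^{-4}\|F\|_\infty)$.

*The term $k=2$.* The tensor $u_2$ is invariant under a simultaneous quarter turn, while $m_s$ is multiplied by $i^s$. So $u_2$ annihilates every wedge of a leading mode with a mode of the next order: the multipliers are $i^{\pm1}$ or $i^{\pm2}$.

In the untwisted case, what remains is the pairing with $m_{1/2}\wedge\overline m_{1/2}$, which we call $K^{-1}a_2(F)$, and an error $O(K^{-3})$. In the twisted case the leading term has rank one, so its exterior square vanishes. Only $O(\vartheta K^{-2})$ remains.

*The term $k=0$.* It is at most $C|\mu_R^+(F)|$. Put $a_0=\mu_R^+(F_{\rm even})$ and $a_1=K^{1/8}\mu_R^+(F_{\rm odd})$. The latter is bounded by Lemma 3. This proves (3).

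Finally, take $F=\varepsilon_e$ at the origin. Only $k=0,2$ occur. Use the single contour $\mathcal C'$. The two propagators each have $\ell^2$ norm $O(R^{-1/2})$, so (5) and (I1) give $N_R(\varepsilon_e)\le C/R$. Recentering handles the other bonds. ∎

## 4. Exact tensors at every scale

Fix a large power of two $L$, and let $\ell=L^j$ and $\ell'=L\ell$. Divide a torus into *cells* of side $\ell'$. A *mesh* is obtained by two operations:

* *refining* some cells into squares of side $\ell$;
* *merging* some $3\times3$ groups of cells into single squares.

The other cells are *plain*. Each merged group must be separated by five plain cells from all other modifications. The resulting squares are the *faces*. Their corners are the mesh vertices, which have degree 3 or 4 and divide the face boundaries into mesh edges.

### 4.1 Inserting holes exactly

To decouple the edges meeting at a vertex, we freeze the spins in a small square. We correct the resulting error by trying again at another place.

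Put the vertex at the origin, and let $s$ be one eighth of the side of its smallest adjacent face. For $n\ge1$, let $D_n$ and $\Omega_n$ be the boxes centered at $z_n=2^{-n}(s,s)$, with radii $2^{-n}s/8$ and $\lfloor4^{-n}s/8\rfloor$. Stop at the first $n$ for which the *hole* $\Omega_n$ is a single site. The boxes $D_n$ are disjoint. Set
$$h_n=\frac{\mathbf 1[\sigma\text{ is constant on }\Omega_n]}{\mu(\sigma\text{ is constant on }\Omega_n)},\qquad\delta_n=1-\mu(h_n\mid\sigma_{\partial D_n}).$$
Lemma 3 gives $\|\delta_n\|_\infty\le C2^{-n/8}$, and the last $\delta_n$ is zero. By telescoping, $\sum_nh_n\prod_{i<n}\delta_i$ has conditional expectation exactly 1 given the spins outside $B_s$.

Average this identity over the four rotations, and split each $h_n$ according to the sign on the hole. A *label* $\lambda$ consists of $n$, a rotation and a sign. We obtain functions
$$g_\lambda=w_n\Delta_\lambda\,\frac{\mathbf 1[\sigma\equiv\pm\text{ on }\Omega_n]}{\mu(\sigma\equiv+\text{ on }\Omega_n)},\qquad w_n=2^{-n^2/32},\quad\Delta_\lambda=\frac1{8w_n}\prod_{i<n}\delta_i.$$
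They satisfy $|\Delta_\lambda|\le C$ and
$$\mu\Big(\sum_\lambda g_\lambda\ \Big|\ \text{spins outside }B_s\Big)=1.\tag{6}$$

From $z_n$, draw a straight arm in the direction of each mesh edge at the vertex. On reaching $\partial B_{3s/4}$, the arm follows that boundary to the mesh edge and then follows the edge. Each edge thus becomes a lattice path between two holes, called its *cut*. The boxes $D_i$ with $i<n$ lie inside one deformed face, to which we assign $\Delta_\lambda$.

At a vertex of a face of side 1, the hole is the vertex itself and the label is its spin. There we take $w=\frac12$, $\Delta=1$ and $n=1$.

### 4.2 Face tensors

Given the labels, let $a_e$ be the spins on the cut of $e$. Let $\nu_e$ be their law under $\mu$ conditioned on the two holes. The leg space of $e$ is
$$\mathcal H_e=\bigoplus_{\text{labels at the ends of }e}L^2(\nu_e).$$
Let $Z_P(a)$ be the partition function of the deformed face $P$. Each bond has weight $e^{\beta_c\sigma\sigma'-f/2}$, and boundary bonds have the square root of this weight. Define
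$$\phi_P=\log Z_P-\tfrac12\sum_{e\subset P}\log\nu_e(a_e)-\sum_{v\in P}\frac{\log\mu(\sigma\equiv+\text{ on }\Omega_v)}{\deg v},\qquad\Phi=\sum_P\phi_P.$$

On a torus with boundedly many faces,
$$|\Phi|\le C\sum_vn_v.\tag{7}$$
Indeed, $e^\Phi$ is a product of three factors:

* the normalized torus partition function, which is of order 1 by (I2);
* the probability of all the holes divided by the product of their plane probabilities, which is of order 1 by Lemma 3(a);
* the conditional law of the cuts divided by $\prod_e\nu_e$.

A cut from $v$ to $v'$ is covered by $O(n_v+n_{v'})$ boxes whose doubles miss the other cuts. One uses boundedly many boxes for each dyadic distance from its ends. Lemma 3(b) therefore bounds the third factor.

The individual terms $\phi_P$ need not be bounded, so we redistribute them. Let the labels be independent, with probabilities proportional to $2^{-n}$. Given the labels, let the $a_e$ be independent with laws $\nu_e$. For a vertex, closed edge or closed face $S$, put
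$$\Phi_S=\mathbb E[\Phi\mid\text{data on }S]-\mathbb E\Phi.$$
Then
$$\Phi-\mathbb E\Phi=\sum_P\tilde\phi_P,\qquad\tilde\phi_P=\Phi_P-\tfrac12\sum_{e\subset P}\Phi_e+\sum_{v\in P}\frac{\Phi_v}{\deg v}.\tag{8}$$
To check this, replace $\Phi$ by one term $\phi_{P_0}$. Conditioning on $S$ is then conditioning on $S\cap P_0$. Each face sharing an edge with $P_0$ cancels that edge. A vertex of $P_0$ of degree $d$ has total coefficient $(d-3)-(d-2)+1=0$.

The same observation shows that $\tilde\phi_P-\log Z_P$ is a sum of functions of single closed edges. It also shows that $\tilde\phi_P$ depends only on the faces touching $P$. We may therefore compute it on a bounded torus, where (7) gives
$$|\tilde\phi_P|\le C\sum_{v\in P}n_v.\tag{9}$$

It remains to distribute the scalar $\mathbb E\Phi$. For a regular mesh it is a bounded constant per face. Give that constant to each face of side $\ell$ or $\ell'$.

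The remainder is a sum of finite-range functions of the set of modifications. By Möbius inversion it is a sum of terms indexed by single merged groups and by sets of refined cells of diameter at most 2. Each term is an alternating sum of values on a bounded torus, so it is bounded by (7). Give it to the merged face, or share it equally among the refined cells as scalar factors.

Let $\gamma_P$ be the constant given to $P$. Define the tensor
$$T_P[F]=e^{\tilde\phi_P+\gamma_P}\prod_{v\in P}w_{n_v}^{1/\deg v}\;\mathbb E_P\Big[F\prod\Delta\ \Big|\ a\Big],\qquad T_P=T_P[1].\tag{10}$$
Here $\mathbb E_P$ is the Ising expectation in $P$, and the last product runs over the $\Delta$ assigned to $P$. The entry is zero unless adjacent legs agree on their common label. An insertion $F\ne1$ is used only in a merged face, within distance $\ell'/4$ of its central cell.

By (6) and (8), the network equals the normalized Ising partition function with these insertions. The construction commutes with translations and quarter turns. For the regular mesh of side 1 it gives $I_c$.

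Call a family of tensors *tame* if, for every $q$, the $i$-th singular value across any one leg is $O_q(i^{-q})$, uniformly in the family.

**Lemma 6.** The tensors $T_P[F]$ with $\|F\|_\infty\le1$ are tame, uniformly in $\ell$. The constants depend on $L$ only within two cells of a refined cell.

*Proof.* Fix a leg $e$ and all labels of $P$, and let $n$ be the largest $n_v$. Let $\pi$ be the probability measure with boundary law proportional to $e^{\tilde\phi_P}\prod\nu_e$ and with the Ising law inside. It is an Ising weight multiplied by functions of single cuts.

By (9), up to the weights $w$ and factors $e^{O(n)}$, the singular values across $e$ are bounded by those of the operator
$$g\mapsto\pi\big(gF\textstyle\prod\Delta\ \big|\ a_e\big),$$
where $g$ depends on the other cuts.

Surround the cut by $q+1$ nested neighbourhoods. The $k$-th has width $\frac{k}{200q}\min(d,s)$, where $d$ is the distance to the nearer hole center and $s$ is the smaller size of the two vertices. These neighbourhoods avoid the other cuts and the supports of $F$ and the $\Delta$. Their boundary spins form a Markov chain under $\pi$.

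Consecutive boundaries have $\kappa=O_q(n)$, by Lemma 3(b) and a dyadic covering. Each transition therefore has Hilbert–Schmidt norm at most $e^{C_qn}$. If a hole is too small for the boundaries to be disjoint, first fix the $O_q(1)$ spins near it. This splits the operator into $O_q(1)$ terms of the same kind.

A product of $q$ Hilbert–Schmidt operators lies in the Schatten class $2/q$. Its quasinorm here is at most $e^{C_qn}$. Since $w_n=2^{-n^2/32}$, the sum over labels converges in that class. ∎

**Lemma 7.**

(a) Suppose arbitrary tensors replace the $T_P$ on a set of faces. Changing the mesh outside a neighbourhood of that set, four faces wide, does not change the contraction.

(b) Let $Q$ be a square of boundedly many faces of the regular mesh of side $\ell$, whose $\ell$-neighbourhood lies in $B_{r/2}$. Let $\Xi$ be a tensor on its boundary edges. Replacing the faces of $Q$ by $\Xi$ is equivalent to inserting a function $F_\Xi$ of the spins on $\partial B_r$, provided there are no other replacements near $B_r$. The map $\Xi\mapsto F_\Xi$ is linear and commutes with quarter turns, and $\|F_\Xi\|_\infty\le C\|\Xi\|$.

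(c) If $\Xi$ is the contraction of mesh tensors in $Q$ with an insertion $F$ well inside $Q$, then $F_\Xi=\mu(F\mid\sigma_{\partial B_r})$.

*Proof.* (a) Enlarge the set by all faces touching it. At each boundary vertex of the enlarged set, all faces carry mesh tensors, so the labels there agree. Sum over the exterior data using (6) and (8). The result is the exterior Ising partition function with its insertions, multiplied by factors determined by the boundary data and the mesh near the set.

(b) For boundary data $\xi$, the faces of $Q$ contract to $\Theta(\xi)\,\mathbb E_Q[\prod\Delta\mid\xi]$ with $\Theta>0$. The product runs over the boundary factors $\Delta$ assigned to faces of $Q$. Let $g'_\lambda$ be $g_\lambda$ with such factors omitted. Replacing the faces by $\Xi$ inserts
$$\hat F=\sum_{\text{labels on }\partial Q}\frac{\Xi(\xi)}{\Theta(\xi)}\prod_{v\in\partial Q}g'_{\lambda_v}.$$
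On a bounded torus, $\mathbb E|\hat F|$ is at most a constant times a contraction of $|\Xi|$ with bounded tensors. So it is at most $C\|\Xi\|$. Put $F_\Xi=\mu(\hat F\mid\sigma_{\partial B_r})$ and apply Lemma 3.

(c) Here $\Xi=\Theta\,\mathbb E_Q[F\prod\Delta\mid\xi]$. Substitute this into $\hat F$ and use (6). ∎

## 5. One renormalization step

At level $j$, a *site* consists of $64\times64$ faces of side $\ell=L^j$. Their contraction is the *core tensor* $A_j^0$. A *block* consists of $64\times64$ cells, equivalently $L\times L$ sites, and is a site at the next level.

We construct tensors $A_j\in X$, starting with $A_0=A_0^0$, that have the following property.

**(B)** In any network, wherever all sites within distance 11 carry $A_j$, the central copy may be replaced by $A_j^0$. This can be done at all such sites at once.

Given $A_j$ and a tensor $b$, place $b$ at the center of a $23\times23$ array of copies of $A_j$. Contract, and project the outer legs onto the leg space of the core. Lemma 7(b), with $r_j=2^{11}\ell$, gives a function that we call $F_b$. As long as $\|A_j\|\le C$, we have
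$$\|F_b\|_\infty\le C\|b\|.$$
If $b\in X$, then $F_b$ is invariant under quarter turns.

### 5.1 The map $\mathcal R_j$

**Step 1: expand.** Write the input tensors as $A_j+b_x$ and expand. Call a site carrying $b_x$ a *defect*. Colour each cell 0, 1 or 2 according as it has no defect, one defect, or more.

Link occupied cells at distance at most 7. A resulting cluster is

* *single* if it is one cell of colour 1;
* *small* if it is not single and has at most four cells;
* *large* otherwise.

In each single or small cluster, mark one cell as the root, averaging over the choices. The marks are part of the colouring.

**Step 2: change the mesh.** Use (B) at all sites farther than 11 from the defects of single clusters and from the cells of the other clusters. By Lemma 7(b), a single cluster becomes the insertion $\sum_xF_{b_x}$. Here $x$ runs over the sites of its cell, and each term is centered at $x$.

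Merge the $3\times3$ cells around each single cluster. Refine the cells within distance 1 of the other clusters, and leave all other cells plain. By Lemma 7, passing to this mesh preserves the contraction.

**Step 3: assign tensors to blocks.** Contract the refined cells of each small cluster into one tensor. Assign it to the block containing the root. Do the same with the merged face of each single cluster. Every other tensor stays in its own block.

A moved tensor is joined only to plain cells, which lie in the same, an adjacent or a diagonal block. We must remove the diagonal bonds.

For a tame tensor $T$ with $d$ legs, let $\varrho_e$ be the reduced density matrix of leg $e$, and put $S_e=\varrho_e^{1/(8d)}$. For any set of legs, $T=(\bigotimes S_e)T'$, with $S_e$ and $T'$ tame. Indeed, in eigenbases of the $\varrho_e$, with eigenvalues $p_{e,i}$, the arithmetic–geometric mean inequality gives
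$$\sum_{\mathbf i}|T_{\mathbf i}|^2\prod_ep_{e,i_e}^{-1/(2d)}\le\|T\|^2+\sum_e\operatorname{tr}\varrho_e^{1/2}.$$
Cauchy–Schwarz then bounds the norm and the tails of $T'$.

For each diagonal bond, split $S_e$ off the plain cell. Place it in the common neighbouring block on the left, as seen from the root block. All bonds now join equal or adjacent blocks.

**Step 4: reweight.** Call a block *heavy* if it contains the root of a small cluster or at least two cells of large clusters. Its tensor has degree at least 2 in $b$.

Every cell of a small or large cluster is within one block of a heavy block. For a large cluster, choose five linked cells including the given one. Their diameter is at most $28<64$, so they meet at most four blocks, and two of them share a block.

Consequently, every tensor whose bound depends on $L$, and every surviving copy of $A_j$, is within two blocks of a heavy block. For each heavy block, multiply the other 24 blocks within distance 2 by a small number $\omega$, and multiply the heavy block by $\omega^{-24}$. The contraction is unchanged.

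**Step 5: sum the colourings locally.** The tensor of a block, and the validity of its marks, are determined by the colouring in its *window*, the blocks within distance 5.

On a leg between two blocks, take the direct sum over colourings of the intersection of their windows. The summand is the tensor product of the bonds crossing that leg. The new tensor is the sum over colourings of the window, with each term placed in the indicated summands.

Window colourings that agree across all legs come from a unique global colouring. The new network therefore has exactly the old contraction. The half-turn about a leg acts on its space as an orthogonal involution, and we embed that space equivariantly in $(V,J)$.

This defines an exact RG map $\mathcal R_j$ with factor $L$. Put $A_{j+1}=\mathcal R_j(A_j)$, the term of degree zero in $b$.

Property (B) is preserved. Suppose all blocks within distance 11 have degree zero. An occupied cell in the central window would force positive degree in its own block or in the block of its root. So the central window is empty, and the empty window gives $A_{j+1}^0$.

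### 5.2 Estimates

Write $M_j=D\mathcal R_j(A_j)$.

**Proposition 8.** For $\omega=\omega(L)$ small enough, the following hold for all $j$. We have $\|A_j\|\le C$. Each derivative of $\mathcal R_j$ is bounded by $C_L$ on the unit ball about $A_j$. For $b\in X$,
$$\|M_jb\|\le CL^2N_{\ell'/4}(F_b)+L^{-1}\|b\|,\tag{11}$$
$$F_{M_jb}=\mu\Big(\sum_{x\in\text{block}}F_b(\cdot+x)\ \Big|\ \sigma_{\partial B_{r_{j+1}}}\Big).\tag{12}$$

*Proof.* The number of window colourings is an absolute constant. If no heavy block is within distance 2, the block contains boundedly many tensors, with bounds independent of $L$ and $A_j$.

The linear terms of such a block contain one merged face. In (10) we may replace each translate of $F_b$ by its conditional expectation at radius $\ell'/4$. There are at most $L^2$ translates, which gives the first term of (11).

A heavy block contributes nothing of degree 0 or 1. Every other block near a heavy one carries a factor $\omega$. So the remaining terms of degree 0 and 1 are $O(C_L\omega)$. Choosing $\omega$ small proves the bound on $A_j$ by induction and completes (11). The derivative bounds follow from Lemma 6 and multilinearity.

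For (12), consider the network defining $F_{M_jb}$. Its outer legs force the colours near its boundary to vanish, and its total degree in $b$ is one. So its colourings consist of exactly one single cluster, in the central block. Lemma 7(c) applies. ∎

Put $(y_0,y_1,y_2)=(2,\frac{15}8,1)$. Consider the derivatives $\partial_t$, $\partial_h$ and $\partial_\beta-\sqrt2\,\partial_t$ of the Ising tensor. They insert the local observables $O^0=1$, $O^1=\sigma$ and $O^2=\varepsilon$. Let $e_0^a$ be the corresponding derivatives of the $64\times64$ contraction, and define
$$e_{j+1}^a=L^{-y_a}M_je_j^a.$$
By (12), $F_{e_j^a}$ is the conditional expectation of $\ell^{-y_a}\sum_{\rm site}O^a$.

Since $N_R(O^a)\le CR^{y_a-2}$, (11) gives $\|e^a_{j+1}\|\le C+\frac12\|e^a_j\|$. Thus $\|e_j^a\|\le C$.

**Lemma 9.** For large $L$ and $j\ge j_0(L)$, there are functionals $c_j^a$ on $X$ with $\|c_j^a\|\le C$ and $c_j^a(e_j^{a'})=\delta_{aa'}$. On their common kernel, $\|M_j\|\le CL^{-1/8}$.

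*Proof.* Apply Proposition 5 with $r=r_j$, $R=\ell'/4$ and $K=L/2^{13}$. By parity and the values on constants, the matrix $a_i(F_{e_j^a})$ is triangular. Its entries are bounded.

By (I1), $N_R(F_{e_j^1})\ge cK^{-1/8}$. Also $N_R(F_{e_j^2}-z)\ge c/K$ for every constant $z$, by comparing $\mu_R^+$ with $\mu$. For large $K$, (3) therefore bounds the diagonal entries away from zero.

Invert this matrix to define $c_j^a$. On the common kernel, (3) and (11) give the bound $CL^2L^{-17/8}+L^{-1}$. ∎

**Lemma 10.** For every $\delta>0$ there are $i<j$, with $i$ and $j-i$ arbitrarily large, and an orthogonal map $U$ of $V$ commuting with $J$, such that
$$\|U^{\otimes4}A_j-A_i\|+\sum_a\|U^{\otimes4}e_j^a-e_i^a\|<\delta.$$

*Proof.* For a bounded family $\mathcal F$ of tensors, put
$$\operatorname{tail}(\mathcal F)=\lim_{k\to\infty}\ \sup_{T\in\mathcal F}\ \max_{\rm legs}\ \operatorname{dist}(T,\{\text{rank}\le k\text{ across the leg}\}).$$
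Tame families have tail zero, and adding one tensor does not change the tail. The tail of a bounded contraction is at most a constant times the sum of the tails of its constituents. To see this, project every leg of every constituent onto finitely many dimensions.

In $A_{j+1}$ all constituents are tame except the copies of $A_j$, and terms containing those carry a factor $\omega$. Hence
$$\operatorname{tail}\{A_j\}\le C_L\omega\operatorname{tail}\{A_j\}.$$
For $\omega$ small, this tail is zero. The same argument then applies to $\{e_j^a\}$.

So, up to an arbitrarily small error, each tuple $(A_j,e_j^0,e_j^1,e_j^2)$ is supported on a $J$-invariant subspace of bounded dimension. Orthogonal maps commuting with $J$ move these subspaces into one fixed finite-dimensional space. Compactness of bounded sets there finishes the proof. ∎

## 6. Proof of Theorem 1

### 6.1 The fixed point

For $n\ge j_0$, write a tensor as $A_n+\sum_au_ae_n^a+s$, with $s$ in the kernel from Lemma 9. Use the norm $\max(|u|_\infty,\|s\|)$. It is equivalent to the Hilbert–Schmidt norm with absolute constants.

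Fix $L$ large, then $\omega$ and $j_0$, and then a small radius $\rho$. From now on constants may depend on these choices. Let $E=\operatorname{diag}(L^{y_a})$. By Proposition 8 and Lemma 9, on the ball of radius $\rho$ each $\mathcal R_n$ has the form
$$(u,s)\mapsto(Eu,0)+g_n(u,s),\qquad g_n(0)=0,\quad\operatorname{Lip}g_n\le\tfrac1{10}.\tag{13}$$

Take $\delta$ very small, and take $i,j,U$ from Lemma 10 with $i$ and $j-i$ large. Define
$$\mathcal R=U^{\otimes4}\circ\mathcal R_{j-1}\circ\cdots\circ\mathcal R_i,\qquad\Lambda=L^{j-i}.$$
Let $\mathcal R_{\rm in}$ be the contraction of $64\times64$ arrays followed by $\mathcal R_0,\dots,\mathcal R_{i-1}$. Both are exact RG maps.

Write the last factor $U^{\otimes4}\mathcal R_{j-1}$ using the level-$i$ coordinates on its target. It also has the form (13), except that $g(0)=O(\delta)$.

Repeat the factors of $\mathcal R$ periodically. A sequence $x_n=(u_n,s_n)$ is an orbit exactly when
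$$u_n=E^{-1}\big(u_{n+1}-g_n^u(x_n)\big),\qquad s_{n+1}=g_n^s(x_n).\tag{14}$$
The right sides define a contraction on two-sided sequences in the ball. Its fixed sequence has size $O(\delta)$ and is periodic by uniqueness. This gives a fixed point $A_*=A_i+O(\delta)$ of $\mathcal R$.

Now apply (14) to forward sequences with a prescribed initial value of $s$. We may start at any level from $j_0$ onward, using the original maps up to level $i$ and the periodic ones afterwards. The initial points whose orbits stay in the ball form an analytic graph $u=\psi(s)$, with $\operatorname{Lip}\psi\le\frac12$ and $\psi(0)=O(\delta)$.

The equations also contract differences in the norm $\sup_n2^n|x_n|$. So all these orbits converge exponentially to the periodic orbit. At level $i$ the graph is the local stable manifold of $A_*$.

### 6.2 The Ising model lies on the stable manifold

At level $j_0$, the Ising family is a three-dimensional analytic surface through the origin. It is tangent to the $u$-space and does not depend on $\delta$. It therefore meets the stable graph at real parameters $(t_*,\beta_*,h_*)$ within $O(\delta)$ of the critical ones.

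For these parameters,
$$Z_{N_k,N_k}\big(I(t_*,\beta_*,h_*)\big)\to Z_{100,100}(A_*).$$
The limit differs by $O(\delta)$ from $Z_{100,100}(A_i)$, which is close to $\mathcal Z(1)$ because $i$ is large. So the limit is positive and is neither 1 nor 2.

A finite positive limit forces $f-t_*$ to be the bulk log partition function per site. Then (I2) forces $(t_*,\beta_*,h_*)=(0,\beta_c,0)$.

At level $i$ the tangent space of the family is spanned by the $e_i^a$, so the crossing is transversal. This proves (c). Passing to the limit on rectangular tori and using (I2) proves (b).

### 6.3 The eigenvalues

Along the periodic orbit, the derivatives are $O(\delta)$-perturbations of maps that send $e_n^a$ to $L^{y_a}e_{n+1}^a$ and contract a complement. The four growth rates are separated.

Exponential dichotomies persist under small perturbations [H, §7.6]. So there are three invariant families of lines within $O(\delta)$ of the $e_n^a$, with one-step multipliers $L^{y_a}+O(\delta)$, and an invariant contracted complement. Hence $D\mathcal R(A_*)$ has simple eigenvalues
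$$\lambda_0>\lambda_1>\lambda_2>1,\qquad\lambda_1^2>\lambda_0,$$
with eigenvectors $v_a=e_i^a+O(\delta)$. The rest of its spectrum lies inside the unit disc. It remains to compute the $\lambda_a$.

Along the Ising orbit, the derivatives of $\mathcal R$ converge to $D\mathcal R(A_*)$ with summable errors. We apply the discrete Levinson theorem [BL], whose variation-of-constants proof is unchanged by an infinite-dimensional contracting part. It says that a tangent vector transverse to the stable manifold evolves as
$$\kappa\lambda_a^k(v_a+o(1))$$
for some $a$ and some $\kappa\ne0$. Call $a$ its *type*. A transversal three-dimensional space contains vectors of all three types.

*The eigenvalues $\lambda_0$ and $\lambda_2$.* Put $Z=Z_{100,100}$. By (I2), the derivative of the $N\times N$ Ising partition function in the direction $x_0\partial_t+x_1\partial_h+x_2(\partial_\beta-\sqrt2\partial_t)$ is
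$$(\mathcal Z(1)+o(1))\big(x_0N^2+x_2(c+o(1))N\big).\tag{15}$$
At level $i$, this shows that $DZ(A_i)e_i^0$ and $DZ(A_i)e_i^2$ are bounded away from zero. So $DZ(A_*)v_0$ and $DZ(A_*)v_2$ are nonzero.

For a vector of type $a=0$ or $2$, expression (15) at $N=N_k$ is therefore of order $\lambda_a^k$. Its only possible nonzero orders are $\Lambda^{2k}$ and $\Lambda^k$. Hence
$$\lambda_0=\Lambda^2,\qquad\lambda_2=\Lambda.$$
The expression vanishes for $\partial_h$, so $\partial_h$ has type 1.

*The eigenvalue $\lambda_1$.* Put $A^{(k)}(x)=\mathcal R^k\mathcal R_{\rm in}I(0,\beta_c,\lambda_1^{-k}x)$. Then
$$A^{(k+1)}(x)=\mathcal R\big(A^{(k)}(x/\lambda_1)\big).\tag{16}$$
The first derivatives at $x=0$ converge to $\kappa v_1$. Since $\lambda_1^2>\lambda_0$, the second derivatives converge to $\kappa^2v''$, where
$$\lambda_1^2v''=D\mathcal R(A_*)v''+D^2\mathcal R(A_*)(v_1,v_1).$$
Therefore
$$\lambda_1^{-2k}\,\partial_h^2Z_{N_k,N_k}\to\kappa^2\mathfrak q,\qquad\mathfrak q=D^2Z(A_*)(v_1,v_1)+DZ(A_*)v''.\tag{17}$$

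We check that $\mathfrak q\ne0$. For the individual factors, the normalized second derivatives obey
$$v''_{n+1}=\xi_n^{-2}\big(D\mathcal R_nv_n''+D^2\mathcal R_n(v_n',v_n')\big).$$
Here $v_n'=e_n^1+O(\delta)$ spans the magnetic line, and $\xi_n=L^{15/8}+O(\delta)$ is its multiplier. This recursion is an affine contraction, because $L^2\ll L^{15/4}$.

The unclosed Ising orbit, with field scaled by $L^{-15n/8}$, obeys the same recursion up to $O(\delta)$ between levels $i$ and $j$. At level $j$ the two second derivatives thus differ by $O(\delta+2^{-(j-i)})$. Up to that error, $\mathfrak q$ equals $L^{-15j/4}\partial_h^2Z_{N,N}$ with $N=6400L^j$. This is bounded below by (I1), so $\mathfrak q\ne0$.

Finally, $\partial_h^2Z_{N_k,N_k}\asymp\Lambda^{15k/4}$ by (I1). Then (17) gives $\lambda_1=\Lambda^{15/8}$, which proves (a). ∎

## 7. Proof of Corollary 2

Expand $\prod_x\big(1+(e^{\lambda W_x}-1)\big)$. Colour each selected plaquette by a proposed configuration of the spins on which $W_x$ depends. Every plaquette within range checks that proposal against its own spins. Transmit the colours as in Step 5.

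As in Step 4, let each selected plaquette give a small fixed factor to the other plaquettes in its window and take the reciprocal factors itself. This gives an exact representation $I_\lambda(t,\beta,h)\in X$, analytic in all parameters. Its entries with an empty window are those of $I$. Choosing the fixed factor small, and then $|\lambda|$ small, makes $I_\lambda$ as close to $I$ as we wish in the $C^1$ norm.

By Theorem 1(c) and the implicit function theorem, $\mathcal R_{\rm in}I_\lambda$ crosses the stable manifold at parameters $(t_c,\beta_c,h_c)$ analytic in $\lambda$. With $f(\lambda)=f-t_c(\lambda)$, Theorem 1(b) gives (a).

For the unperturbed model, $\partial_t$ has type 0 and $\partial_h$ has type 1. The flag of subspaces defining the types depends continuously on the orbit. So for the perturbed model there is a constant $\mathfrak m$ such that $\partial_h-\mathfrak m\partial_t$ has type 1, with some amplitude $\kappa(\lambda)\ne0$.

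Use (16) along this parameter direction. Since $\lambda_1^n>\lambda_0$ for all $n\ge2$, induction shows that the $n$-th Taylor coefficient converges to $\kappa(\lambda)^n$ times a tensor determined by $\mathcal R$, $A_*$ and $v_1$ alone.

Applying $Z$ shows that every moment of the rescaled magnetization converges to its nearest-neighbour limit, up to a common change of scale. Those limits satisfy Newman's Gaussian moment bounds [N], so they determine the law. This proves (b). ∎
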